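\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Arn}{\operatorname{Arn}}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\Morse}{\operatorname{Morse}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Tors}{\operatorname{Tors}}

\title{Arnold Conjecture beyond Floer Homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The least number of $1$-periodic orbits of a nondegenerate Hamiltonian on a closed symplectic manifold lies between the integral Floer bound of Bai--Xu and the Morse number. We show that it is not given by the Floer bound, nor by any other invariant of the symplectic deformation class. We construct simply connected projective manifolds on which the strong Arnold conjecture holds in the canonical K\"ahler class, but fails by any prescribed amount for K\"ahler forms arbitrarily close by. The lower bound comes from a new constraint on periodic orbits, which compares the cup products in all characteristics at once.
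\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, $(M,\omega)$ is a closed connected symplectic manifold of dimension $2n$. A Hamiltonian $H:S^1\times M\to\mathbb R$ is nondegenerate when the graph of its time-one map is transverse to the diagonal. The \emph{Arnold number} $\Arn(M,\omega)$ is the least number of contractible $1$-periodic orbits that such a Hamiltonian can have. Small autonomous Hamiltonians show that it is at most $\Morse(M)$, the least number of critical points of a Morse function. The strong Arnold conjecture \cite[Appendix 9]{Arnold} asserts equality.

For a finitely generated abelian group $\Gamma$, put $\tau_p(\Gamma)=\dim(\Tors\Gamma\otimes\F_p)$. Then $\tau(\Gamma)=\max_p\tau_p(\Gamma)$ counts the invariant factors of $\Gamma$. Write $N$ for the minimal Chern number, so that $c_1(\pi_2(M))=N\Z$, and set
\[
\Fl(M,\omega)=\dim H^*(M;\mathbb Q)+2\sum_{j\in\Z/2N}\tau\Big(\bigoplus_{d\equiv j}H^d(M;\Z)\Big).
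\]
Bai and Xu \cite[Theorem A]{BX} proved the first of the inequalities
\begin{equation}\label{eq:chain}
\Fl(M,\omega)\le\Arn(M,\omega)\le\Morse(M).
\end{equation}
If $M$ is simply connected and $n\ge3$, then by Smale \cite{Smale}
\begin{equation}\label{eq:smale}
\Morse(M)=\dim H^*(M;\mathbb Q)+2\sum_{d\in\Z}\tau\big(H^d(M;\Z)\big).
\end{equation}
The two ends of \eqref{eq:chain} can differ because $\Z/2\oplus\Z/3$ is cyclic: torsion of coprime orders, in degrees congruent modulo $2N$, is counted twice by $\Morse$ and once by $\Fl$.

Our main result is that neither end, and no other deformation invariant, computes the Arnold number.

\begin{thma}\label{A}
For every $r\ge1$ and every sufficiently large $n$ there are a simply connected projective manifold $M$ of complex dimension $n$, a K\"ahler form $\omega$ and a closed real $(1,1)$-form $\alpha$ with the following properties.
\begin{enumerate}
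\item $\Arn(M,\omega)=\Morse(M)\ge\Fl(M,\omega)+2r$.
\item $\Arn(M,\omega+\varepsilon\alpha)\le\Morse(M)-2r$ for all $\varepsilon$ in a sequence of open intervals which converges to $0$.
\end{enumerate}
\end{thma}

Thus there is no sharp form of the nondegenerate Arnold conjecture whose bound depends only on the smooth manifold, its Chern classes and its Gromov--Witten invariants. Part (1) cannot be deduced from the chain homotopy type of the Floer complex, which has a representative of rank $\Fl(M,\omega)$.

Let us place this in context. After the work of Conley--Zehnder \cite{CZ} on tori, Floer \cite{Floer} bounded the Arnold number of a monotone manifold by its Betti numbers. Hofer--Salamon \cite{HS} and Ono \cite{Ono} treated semi-positive manifolds. For arbitrary $(M,\omega)$ the bound is due to Fukaya--Ono \cite{FO}, Liu--Tian \cite{LT} and Ruan \cite{Ruan} over $\mathbb Q$, to Abouzaid--Blumberg \cite{AB} over finite fields, and to Bai--Xu over $\Z$; see also Rezchikov \cite{Rez}. The fundamental group gives further bounds \cite{OP,Barraud,DRG}. For simply connected manifolds we know of no earlier lower bound which exceeds $\Fl$.

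Bai and Xu suggested \cite[Section 1.4.1]{BX} that the sharp bound might involve the minimal Chern number. This has since received strong support. The strong Arnold conjecture was disproved in \cite{OAI1}. Simply connected counterexamples, built from a Hamiltonian involution and torsion at two primes, were found in \cite{OAI2}, and the example of \cite{OAI3} has $\Arn=\Fl<\Morse$. This left $\Fl$ as the natural candidate for the Arnold number, and Theorem \ref{A} rules it out. The conjecture for degenerate fixed points, which we do not discuss, is also false \cite{OAI4,Jiao,BK,Two}. In \cite{Two} very few degenerate fixed points are obtained for suitably chosen symplectic forms.

\subsection{Proof strategy}

Call $(M,\omega)$ \emph{negatively monotone} if $N\ge1$ and $\omega=-\lambda c_1$ on $\pi_2(M)$ for some $\lambda>0$. Call it \emph{sphere-free} if some compatible almost complex structure has no nonconstant holomorphic spheres. A contractible orbit $x$ has a degree $|x|\in\Z/2N$. This is its Conley--Zehnder index, normalized to equal the Morse index for small autonomous Hamiltonians. The new constraint is the following.

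\begin{thma}\label{B}
Let $(M,\omega)$ be negatively monotone and sphere-free, and let $H$ be nondegenerate. The contractible $1$-periodic orbits of $H$ can be numbered $x_1,\dots,x_m$ so that for every field $\Bbbk$ there is a chain of graded ideals
\[
H^*(M;\Bbbk)=I^1\supseteq I^2\supseteq\dots\supseteq I^{m+1}=0
\]
in which each $I^\ell/I^{\ell+1}$ is either zero, or one-dimensional of degree congruent to $|x_\ell|$ modulo $2N$.
\end{thma}

What matters is that the numbering does not depend on $\Bbbk$. The degrees in a composition series of $H^*(M;\Bbbk)$ spell a word in the alphabet $\Z/2N$. Theorem \ref{B} says that the single word $|x_1|\cdots|x_m|$ contains such a word as a subsequence for every field. The usual Morse inequalities record only how often each letter occurs. If two primes force their letters to appear in incompatible orders, more orbits are needed. Here is a situation in which this recovers the whole Morse number.

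\begin{thma}\label{C}
Let $(M,\omega)$ be simply connected, negatively monotone and sphere-free, with $c:=n-N\ge0$. Suppose that there is an integer $k$ with $2c+2\le k$ and $2k+3\le n$ such that:
\begin{enumerate}
\item[(C1)] in $H^*(M;\F_2)$, the product of two nonzero homogeneous classes of degrees at most $k+1$ is nonzero;
\item[(C2)] $\tau(H^d(M;\Z))=\tau_2(H^d(M;\Z))$ for $d=k,k+1,k+2$;
\item[(C3)] for every prime $p$, each nonzero homogeneous class of degree at most $2c+1$ in $H^*(M;\F_p)$ generates an ideal whose parts of degrees $k$ and $k+1$ have total dimension at least $\Morse(M)-\Fl(M,\omega)$.
\end{enumerate}
Then $\Arn(M,\omega)=\Morse(M)$.
\end{thma}

The order in Theorem \ref{B} exists because action and index are proportional on spheres. When a sphere of Chern number $N$ has small positive area, coprime torsion can instead be merged.

\begin{thma}\label{D}
Let $(M,\omega_0)$ be simply connected, and suppose that:
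\begin{enumerate}
\item[(D1)] $n/2<N\le n-3$;
\item[(D2)] the lists of invariant factors of $H_2(M;\Z)$ and $H_{2N+2}(M;\Z)$ contain sublists $a_1,\dots,a_r$ and $a_1',\dots,a_r'$ with $\gcd(a_j,a_j')=1$ for each $j$.
\end{enumerate}
Let $A\in\pi_2(M)$ satisfy $c_1(A)=N$ and $\omega_0(A)=0$, and let $\alpha$ be a closed $2$-form with $\alpha(A)>0$. Then $\Arn(M,\omega_0+\delta\alpha)\le\Morse(M)-2r$ for all small $\delta>0$.
\end{thma}

The two sets of hypotheses can be met simultaneously.

\begin{thma}\label{E}
For every $r\ge1$ and every sufficiently large $n$ there is a simply connected projective manifold of complex dimension $n$ which has ample canonical bundle, contains no rational curves, has $b_2=h^{1,1}=2$, and satisfies \textup{(D1)}, \textup{(D2)} and, for some $k$ as in Theorem \ref{C}, \textup{(C1)--(C3)}.
\end{thma}

\begin{proof}[Proof of Theorem \ref{A}]
Take $M$ from Theorem \ref{E} and a K\"ahler form $\omega$ in the class $-c_1(M)$. Theorem \ref{C} gives $\Arn(M,\omega)=\Morse(M)$. Since $b_2=2$, there are $A,B\in\pi_2(M)$ with $c_1(A)=N$, $c_1(B)=0$ and $B$ of infinite order. Choose a closed real $(1,1)$-form $\alpha$ with $\alpha(B)=1$. For a large integer $\nu$ put $\varepsilon_\nu=N/(\alpha(A)+\nu)$. The form $\omega+\varepsilon_\nu\alpha$ is K\"ahler and vanishes on $A+\nu B$. By Theorem \ref{D}, the inequality in (2) holds on an open interval with left endpoint $\varepsilon_\nu$. As $\Fl$ is a deformation invariant, (2) and \eqref{eq:chain} give the inequality in (1).
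\end{proof}

\subsection{Discussions}

\subsubsection{Earlier ideas}
That cup products move the action in a definite direction is the basis of the cup-length estimates of Floer \cite{Floer}, L\^e--Ono \cite{LO} and Schwarz \cite{Schwarz}. The function by which we order the orbits is the augmented action used by Ginzburg--G\"urel \cite{GG}. The dependence of spectral invariants on the coefficients is studied by Kawamoto--Shelukhin \cite{KS}. Our contribution in Theorems \ref{B} and \ref{C} is to play the ring structures at different primes against each other. Theorem \ref{D} uses the same arithmetic as \cite{OAI2}, but needs no involution. The manifolds in Theorem \ref{E} approximate classifying spaces, following Serre, Atiyah--Hirzebruch \cite{AH} and Ekedahl \cite{Ekedahl}.

\subsubsection{Limitations}
We do not determine the Arnold number in general. The dimension of our examples grows with $r$, and we make no claim about the ratio $\Arn/\Fl$. The sphere-free hypothesis enters only through Proposition \ref{package}, and it lets us use classical Floer theory. We expect that the foundations of \cite{BX,BX26} remove it, but we do not need this.

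\subsection{Outline}
Section \ref{s2} recalls the Floer theory we use and proves Theorem \ref{B}. Section \ref{s3} proves Theorem \ref{C}. Sections \ref{s4} and \ref{s5} prove Theorems \ref{D} and \ref{E}, and use no Floer theory.

\section{Recap of filtered Floer theory and the order of the orbits}\label{s2}

We use cohomological conventions. A capped orbit $\bar x$ has a degree $|\bar x|\in\Z$ and an action $\mathcal A(\bar x)$. For a critical point of a small autonomous Hamiltonian, with the constant cap, these are the Morse index and the critical value. Recapping by $A\in\pi_2(M)$ adds $2c_1(A)$ to the degree and $\omega(A)$ to the action.

Let $(M,\omega)$ be negatively monotone and sphere-free. We identify caps which differ by a sphere with $c_1=0$, and write $q$ for recapping by a sphere with $c_1=N$. Each degree contains finitely many capped orbits, so no Novikov completion is needed. The following is standard; see \cite{Floer,FHS,PSS} and \cite[Chapter 12]{MS}.

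\begin{prop}\label{package}
Let $H$ be nondegenerate and let $CM^*$ be a Morse cochain complex of $M$ over $\Z$. There is a cochain complex $CF^*(H)$ of $\Z[q^{\pm1}]$-modules, freely generated over $\Z$ by the capped orbits, with these properties.
\begin{enumerate}
\item The differential does not decrease the action.
\item There is a $\Z[q^{\pm1}]$-linear chain homotopy equivalence $CM^*\otimes\Z[q^{\pm1}]\to CF^*(H)$.
\item For every field $\Bbbk$ and every $a\in H^d(M;\Bbbk)$ there is a $\Bbbk[q^{\pm1}]$-linear chain map of degree $d$ on $CF^*(H)\otimes\Bbbk$ which does not decrease the action, and which corresponds in cohomology, under \textup{(2)}, to the cup product with $a$.
\end{enumerate}
\end{prop}

The map in (2) is the PSS map. The map in (3) counts Floer trajectories with a point constraint. It induces the quantum product, which here equals the cup product.

\begin{proof}[Proof of Theorem \ref{B}]
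The number
\[
\widetilde{\mathcal A}(x)=\mathcal A(\bar x)+\tfrac{\lambda}{2}|\bar x|
\]
does not depend on the cap. Number the orbits so that $\widetilde{\mathcal A}$ is nondecreasing. Setting $q=1$ gives a $\Z/2N$-graded complex $C$ with basis $x_1,\dots,x_m$ over $\Z$. It is chain homotopy equivalent to $CM^*$ with the reduced grading. Let $C_{\ge\ell}$ be the span of $x_\ell,\dots,x_m$.

A map of positive degree which does not decrease $\mathcal A$ strictly increases $\widetilde{\mathcal A}$. Hence $C_{\ge\ell}$ is a subcomplex, and $C_{\ge\ell}\otimes\Bbbk$ is preserved by the maps in Proposition \ref{package}(3) with $d>0$. Therefore
\[
\mathcal F^\ell=\operatorname{im}\big(H(C_{\ge\ell}\otimes\Bbbk)\to H(C\otimes\Bbbk)=H^*(M;\Bbbk)\big)
\]
is a $\Z/2N$-graded ideal. By the long exact sequence of the pair, $\mathcal F^\ell/\mathcal F^{\ell+1}$ is a subquotient of $\Bbbk x_\ell$.

The \emph{initial form} of a nonzero class is its nonzero homogeneous component of lowest degree. Let $I^\ell$ be the span of the initial forms of elements of $\mathcal F^\ell$. It has the same dimension as $\mathcal F^\ell$ in each residue class of degrees modulo $2N$. If $a$ is homogeneous and $b_0$ is the initial form of $b$, then $ab_0$ is zero or the initial form of $ab$. So $I^\ell$ is a graded ideal, and the chain $(I^\ell)$ has the required properties.
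\end{proof}

\section{Proof of the strong Arnold inequality}\label{s3}

We first record a form of the Morse inequalities over $\Z$; compare \cite[Section 4.7]{BX}. All complexes in this section are free of finite rank over $\Z$. For such a complex $D$ put
\[
\mu_i(D)=\rank H^i(D)+\tau(H^i(D))+\tau(H^{i+1}(D)).
\]

\begin{lemma}\label{count}
Let $D\to D'$ be a chain map, where $D'$ is $\Z/2N$-graded and $D$ is graded by $\Z$ or $\Z/2N$. Suppose that for every prime $p$ it is injective on $H^i(D\otimes\F_p)$ and on $H^{i+1}(D\otimes\F_p)$. Then $\rank (D')^i\ge\mu_i(D)$.
\end{lemma}

\begin{proof}
Since $H^j(D)\otimes\F_p$ embeds naturally in $H^j(D\otimes\F_p)$, the map $H^j(D)\otimes\F_p\to H^j(D')\otimes\F_p$ is injective for $j=i,i+1$. The case $j=i$ shows that the cocycles in $(D')^i$ have rank at least $\rank H^i(D)+\tau(H^i(D))$. The case $j=i+1$, restricted to the torsion summand, shows that $\tau(H^{i+1}(D'))\ge\tau(H^{i+1}(D))$. The differential on $(D')^i$ has rank at least $\tau(H^{i+1}(D'))$. Add the two estimates.
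\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
We keep the notation of Section \ref{s2}, and write $I_p^\ell$ and $\mathcal F_p^\ell$ for the ideals over $\F_p$. Put $E=\Morse(M)-\Fl(M,\omega)$, and let $m_j$ be the number of orbits of degree $j\in\Z/2N$. Suppose for contradiction that $m<\Morse(M)$.

Note that $2N=2n-2c$ and $n\ge4c+7$. So a residue class modulo $2N$ meets $[0,2n]$ either in two degrees $i$ and $i+2N$ with $0\le i\le2c$, or in one degree strictly between $2c$ and $2N$.

\medskip\noindent\emph{Step 1. In four degrees, almost every orbit is used by the prime $2$.}
Say that $x_\ell$ is \emph{used} if $I_2^\ell\ne I_2^{\ell+1}$. Lemma \ref{count}, applied to the identity, gives $m_j\ge\mu_j(C)$. Since $\sum_j\mu_j(C)=\Fl(M,\omega)$, we have
\begin{equation}\label{eq:excess}
\sum_j\big(m_j-\mu_j(C)\big)<E,
\end{equation}
with every summand nonnegative. Let $d$ be one of $k$, $k+1$, $2n-k-1$, $2n-k$. Both $d$ and $d+1$ lie strictly between $2c$ and $2N$. By (C2) and the duality $\Tors H^d\cong\Tors H^{2n+1-d}$, we get $\mu_d(C)=\dim H^d(M;\F_2)$. This is the number of used orbits of degree $d$. By \eqref{eq:excess}, fewer than $E$ orbits of these four degrees are unused.

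\medskip\noindent\emph{Step 2. The prime $2$ determines a cut.}
Let $\ell$ be least such that $I_2^\ell$ vanishes in all degrees $\le k+1$. Then $I_2^{\ell-1}$ contains a nonzero homogeneous class $a$ of degree $\le k+1$. By (C1), multiplication by $a$ is injective on $H^j(M;\F_2)$ for $j\le k+1$. By Poincar\'e duality, the ideal $(a)$ contains $H^{2n-j}(M;\F_2)$ for these $j$. The quotient $I_2^{\ell-1}/I_2^\ell$ is spanned by $a$, so $I_2^\ell$ contains all classes of degree $\ge2n-k-1$.

Hence the used orbits of degrees $k,k+1$ all precede $x_\ell$, and no used orbit of degree $2n-k-1$ or $2n-k$ does. With Step 1 this gives:
\begin{enumerate}
\item[(a)] fewer than $E$ of $x_\ell,\dots,x_m$ have degree $k$ or $k+1$;
\item[(b)] fewer than $E$ of $x_1,\dots,x_{\ell-1}$ have degree $2n-k-1$ or $2n-k$.
\end{enumerate}

\medskip\noindent\emph{Step 3. Every prime respects the cut.}
Let $p$ be any prime. By (a), $I_p^\ell$ has dimension less than $E$ in degrees $k$ and $k+1$ together. By (C3) it vanishes in degrees $\le2c+1$. The orthogonal complement of $I_p^\ell$ for the Poincar\'e pairing is also a graded ideal. By (b) it too has dimension less than $E$ in degrees $k$ and $k+1$, so it too vanishes in degrees $\le2c+1$. In other words, $I_p^\ell$ contains all classes of degree $\ge2N-1$.

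A homogeneous class is its own initial form, and a degree $d\ge2N-1$ is the largest in its residue class. Therefore
\begin{equation}\label{eq:cut}
\mathcal F_p^\ell\cap H^i(M;\F_p)=0\quad(i\le2c+1),\qquad H^d(M;\F_p)\subseteq\mathcal F_p^\ell\quad(d\ge2N-1).
\end{equation}

\medskip\noindent\emph{Step 4. Counting on both sides of the cut.}
Fix $0\le i\le2c$. By the first half of \eqref{eq:cut}, Lemma \ref{count} applies to $CM^*\to C\to C/C_{\ge\ell}$. So at least $\mu_i(CM^*)$ orbits of degree $i$ precede $x_\ell$.

By the second half, the $\Z$-linear dual of $C_{\ge\ell}\to C\to CM^*$ is injective on $H_d(M;\F_p)$ for $d\ge2N-1$. Apply Lemma \ref{count} to it in the homological degrees $d=i+2N$ and $d-1$. We find that $C_{\ge\ell}$ has at least
\[
b_d(M)+\tau(H_d(M;\Z))+\tau(H_{d-1}(M;\Z))=\mu_{i+2N}(CM^*)
\]
generators of degree $i$. Thus $m_i\ge\mu_i(CM^*)+\mu_{i+2N}(CM^*)$. For $2c<j<2N$ we have $m_j\ge\mu_j(C)\ge\mu_j(CM^*)$. Summing and using \eqref{eq:smale} gives $m\ge\Morse(M)$, a contradiction.
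\end{proof}

\section{Merging torsion after a deformation}\label{s4}

This section proves Theorem \ref{D}. Put $c=n-N\ge3$ and $\omega_\delta=\omega_0+\delta\alpha$. By (D1), $N\ge4$.

The plan is as follows. The critical points which carry the two kinds of torsion are placed on two submanifolds of dimension $2c$. A Morse function is normally minimal along one and normally maximal along the other. The normal indices differ by $2N$, and the sphere $A$ compensates for the differences in both index and action. This lets us join the two submanifolds into one clean manifold of fixed points, on which critical points cancel by ordinary Morse theory.

\subsection{Two sheets}

A \emph{sheet} is a compact $2c$-dimensional cobordism $F$ between manifolds with boundary, together with a Morse function $G:F\to[-10,10]$. We require that $(F,G)$ be a product on a collar of the side boundary, and that all regular levels of $G$ be connected and simply connected.

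By \cite{Smale} and \cite[Theorems 4.8 and 7.6]{Milnor}, there is a Morse function $f$ on $M$ with $\Morse(M)$ critical points, ordered by index, whose incidence matrices are in Smith normal form. It has no points of index $1$ or $2n-1$, and its regular levels are simply connected. Select $r$ pairs of points of indices $(2,3)$ with incidence numbers $a_j$, and $r$ pairs of indices $(2N+2,2N+3)$ with incidence numbers $a_j'$. After rearranging the critical values we may assume the following, for some $L>0$.
\begin{itemize}
\item The first pairs are the only critical points in $f^{-1}[-10,10]$, and have values $\frac14$ and $\frac34$.
\item The second pairs are the only critical points in $f^{-1}[L-10,L+10]$, and have values $L-\frac34$ and $L-\frac14$.
\item A gap of length $30$ separates the critical values of index $\le n$ from the others.
\end{itemize}

\begin{lemma}\label{sheets}
There are submanifolds $F_-,F_+\subset M$ which are sheets for $G=f$ and $G=f-L$ respectively. The critical points of $G$ are the selected points. They have indices $2$ and $3$ in $F_\pm$, with incidence matrices $\operatorname{diag}(a_j)$ and $\operatorname{diag}(a_j')$. The sheets have tubular neighborhoods, with projection $\pi$ and fiber norm $|z|$, on which
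\begin{equation}\label{eq:normal}
f=G\circ\pi+|z|^2\qquad\text{and}\qquad f=L+G\circ\pi-|z|^2 .
\end{equation}
\end{lemma}

\begin{proof}
To treat $F_+$ we replace $f$ by $-f$. So it suffices to construct $F_-$ for pairs of indices $(i,i+1)$, where $2\le i\le2c-3$. In the level $V=f^{-1}(\frac12)$, let $R$ be the union of the ascending spheres of the lower points and $T$ the union of the descending spheres of the upper points. They meet transversally in finitely many points.

In a Morse chart at each of the $2r$ critical points, choose an oriented $2c$-dimensional coordinate subspace containing the descending directions. Along the flow these subspaces cut out two germs of oriented $(2c-1)$-manifolds in $V$. One, $\Sigma_T$, contains $T$. The other, $\Sigma_R$, meets $R$ in a union $R_0$ of spheres of dimension $2c-i-1$.

By changing the gradient-like vector field we may move $(T,\Sigma_T)$ by any isotopy of $V$. Slide the points of $T\cap R$ along $R$ into $R_0$. Straighten $T$ near them so that it lies in $\Sigma_R$. Then rotate the normal directions of $T$ so that $\Sigma_T=\Sigma_R$ near these points, with orientations. After shrinking, $\Sigma=\Sigma_R\cup\Sigma_T$ is an embedded oriented plumbing with $\Sigma\cap R=R_0$. The complement $\Sigma\setminus(R_0\cup T)$ deformation retracts to $\partial\Sigma$.

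The flow identifies $V\setminus(R\cup T)$ with the complement of a set of dimension $i$ in $f^{-1}(-10)$, so this space is simply connected. We can therefore attach embedded $1$-handles and $2$-handles to $\Sigma$, away from $R\cup T$, until $\Sigma\setminus(R_0\cup T)$ is connected and simply connected. The cores exist by general position. They can be thickened to dimension $2c-1$ because oriented Grassmannians are simply connected.

Let $F_-$ consist of the flow lines in $f^{-1}[-10,10]$ through $\Sigma$ and those through small neighborhoods of the critical points in the chosen subspaces. It is a submanifold, equal to the chosen subspace near each critical point. It contains all flow lines between the selected points, so the incidence matrix is unchanged. Each regular level of $F_-$ contains a copy of $\Sigma\setminus(R_0\cup T)$ whose complement has codimension at least $2$. Hence $F_-$ is a sheet.

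Finally, take a tubular neighborhood which is given by the Morse charts near the critical points, where \eqref{eq:normal} already holds. Elsewhere, slide its points along the flow until \eqref{eq:normal} holds. Along $F_-$ this changes the differential by a shear tangent to $F_-$, so the result is again a tubular neighborhood.
\end{proof}

\subsection{A tube around the sphere}

Let $D=(-1,1)^{2c-1}\times(-10,10)$, with coordinates $v=(\sigma,w,s,\dots,t)$.

\begin{lemma}\label{tube}
After moving $f$ and $F_\pm$ by a diffeomorphism, shortening the collars of $F_\pm$, and adding an exact form to $\alpha$, the following holds. There are a disk bundle $Y$ of total dimension $2N$ over a $2$-sphere $S$, points $P_\pm\in S$, and an open embedding $Y\times D\subset M$ with $[S]=A$, such that:
\begin{enumerate}
\item on $Y\times D$, the form $\omega_\delta$ is the sum of a form on $Y$ and a fixed constant form on $D$; the latter is a sum of multiples of $d\sigma\wedge dw$, $ds\wedge dt$ and a form in the remaining coordinates; and $S$ is $\omega_0$-isotropic;
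\item $f(y,v)=h(y)+t$ for a function $h$ on $Y$;
\item $F_-$ meets $Y\times D$ in $\{P_-\}\times\{\sigma\le-\frac12\}$, and $F_+$ meets it in $\{P_+\}\times\{\sigma\ge\frac12\}$; near these sets $\pi(y,v)=(P_\pm,v)$.
\end{enumerate}
\end{lemma}

By Moser's theorem, adding an exact form to $\alpha$ changes $\omega_\delta$ only by a diffeomorphism when $\delta$ is small. By (3), $h$ has a nondegenerate local minimum $0$ at $P_-$ and a nondegenerate local maximum $L$ at $P_+$.

\begin{proof}
Since $\omega_0(A)=0$, Gromov's $h$-principle for subcritical isotropic embeddings \cite[Section 12.4]{EM} represents $A$ by an embedded isotropic sphere $S$. Its symplectic normal bundle has complex rank $n-2>c$, so it splits off a trivial summand $\mathbb C^c$. The isotropic neighborhood theorem gives a symplectic product $Y\times D$, where $D$ is scaled to be small. We may take $\alpha$ on it to be pulled back from $Y$. This gives (1), which survives shrinking $Y$ and rescaling the coordinates of $D$. By isotopy extension, it remains to isotope this tube, after shrinking, to a smooth tube satisfying (2) and (3).

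Off the critical points choose a gradient-like field $\xi$ with $\xi f=1$. Over the collars of $F_\pm$ we take it to lift the product direction and to preserve $|z|$. Choose $P_\pm$ in these collars with $G(P_\pm)=0$.

Represent $A$ by a sphere in the level of $f$ at the middle of the gap. Push out two thin fingers to $P_\pm$ along generic arcs in $f^{-1}[0,L]$, with tips in the fibers $\pi^{-1}(P_\pm)$. The arcs miss the ascending and descending manifolds of all critical points of index between $2$ and $2n-2$. So the flow of $\xi$ is defined on the new sphere for times $|t|\le10$. By general position it sweeps out an embedded $S^2\times[-10,10]$, which meets $F_\pm$ only in the flow lines of $P_\pm$. The new sphere is homotopic, hence isotopic, to $S$.

Its normal bundle inherits a splitting from the tube. Homotope this splitting so that $\partial_t$ becomes $\xi$; there is no obstruction, as the sphere $S^{2n-3}$ is $2$-connected. Homotope it further so that at $P_\pm$ the $Y$-directions are tangent to the fiber of $\pi$ and the $D$-directions are tangent to $F_\pm$. Here $\sigma$ is to be the collar coordinate, pointing out of $F_-$ and into $F_+$.

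Now thicken the sphere to a hypersurface $\{t=0\}$ transverse to $\xi$, using the tubular neighborhoods of $F_\pm$ near $P_\pm$. Slide this hypersurface along $\xi$ so that $f$ depends only on $y$ on it. Near $P_\pm$ no sliding is needed. Its image under the flow of $\xi$ is a tube satisfying (2), with $\{P_\pm\}\times D\subset F_\pm$. Shortening the collars gives (3).
\end{proof}

\subsection{Joining and flattening the sheets}

Choose a path $y(\sigma)$ in $S$, equal to $P_-$ for $\sigma\le-\frac18$ and to $P_+$ for $\sigma\ge\frac18$. The \emph{bridge} is the set of points $(y(\sigma),v)$ for which the first $2c-1$ coordinates of $v$ lie in $[-\frac12,\frac12]$. Let $F$ be the union of $F_-$, $F_+$ and the closure of the bridge, with corners rounded. Extend $G$ over the bridge by $t$. The levels of $G$ on $F$ are boundary connected sums of its levels on $F_\pm$, so $F$ is a sheet.

The function $G$ has $4r$ critical points on $F$, and $\operatorname{diag}(a_j,a_j')$ is equivalent over $\Z$ to $\operatorname{diag}(1,a_ja_j')$. Since $\dim F\ge6$ and the levels are simply connected, handle slides and cancellation \cite[Theorems 7.6 and 6.4]{Milnor} remove $r$ pairs. These operations take place away from the boundary. We obtain a Morse function $G_1$ on $F$ with $2r$ critical points. It agrees with $G$ outside a compact subset of the interior of $F\cap\{|G|<2\}$. Let $Z$ be a compact domain in that interior, whose own interior contains this subset and all critical points of $G$.

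Extend the tubular neighborhoods over the bridge by $\pi(y,v)=(y(\sigma),v)$, with a fiber norm independent of $t$. Write $G$ also for $G\circ\pi$. Let $\chi=(\chi_0\circ\pi)\,\chi_1(|z|^2)$ be a cutoff with values in $[0,1]$, chosen as follows. The function $\chi_1$ is nonincreasing, equals $1$ near $0$, and has small support. The function $\chi_0$ vanishes near the side boundary of $F$, equals $1$ outside a thin collar disjoint from $Z$, and is constant in the product direction of that collar. In particular $\chi$ is independent of $t$ on the tube.

Let $\theta:\mathbb R\to\mathbb R$ be smooth and nondecreasing, with $\theta=0$ on $[-2,2]$ and $\theta(t)=t$ for $|t|\ge3$. For $0\le\eta\le1$ define
\[
f_\eta=f+(1-\eta)\,\chi\cdot\big(\theta(G)-G\big).
\]

\begin{lemma}\label{flat}
For $\eta>0$, the function $f_\eta$ is Morse and has the same critical points as $f$. On the tube $\partial_tf_\eta>0$, and $\partial_tf_\eta=1$ where $|t|\ge3$.
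\end{lemma}

\begin{proof}
On the tube $\partial_tf_\eta=1-(1-\eta)\chi\,(1-\theta')\ge\eta$. Near $F_\pm$, differentiate along a lift of a gradient-like field of $G$ which preserves $|z|$ and $\chi_0$. The same computation shows that critical points of $f_\eta$ lie over critical points of $G$. At those in $F_-$ we have $\theta(G)-G<0$. So on the fiber $f_\eta$ is a function of $|z|^2$ with derivative at least $1$. At those in $F_+$ we have $\theta(G)-G>0$, and the derivative is at most $-1$. Near the selected points $f_\eta=\mathrm{const}+\eta G\pm|z|^2$.
\end{proof}

\subsection{The return map}

Put $\kappa=\omega_\delta(A)/L$, a positive multiple of $\delta$. Let $\phi_h$ be the time-one flow of $\kappa h$, defined near $S$ in $Y$.

\begin{lemma}\label{return}
For small $\delta>0$ and every $\rho>0$ there is a smooth family of Hamiltonians $K_{\sigma,u}$ on $Y$, with time variable $u\in[0,1]$ and time-one maps $\psi_\sigma$, having the following properties.
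\begin{enumerate}
\item $K$ is supported in a fixed compact neighborhood of $S$, vanishes for $|\sigma|\ge\frac14$, and satisfies $|K|<\rho$.
\item The point $y(\sigma)$ is a nondegenerate fixed point of $\psi_\sigma\circ\phi_h$.
\item Along the trajectory of $K_\sigma$ from $\phi_h(y(\sigma))$ to $y(\sigma)$, the function $\partial_\sigma K$ is $O(\sqrt\delta)$ uniformly in $\rho$, and its integral over $u$ is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
Regard $P_\pm$ as constant orbits of $\kappa h$ on $Y$. The orbit $P_-$ recapped by $A$ has degree $2N$ and action $\omega_\delta(A)$. The orbit $P_+$ with its constant cap has degree $\dim Y=2N$ and action $\kappa L$. So these capped orbits have equal degrees and equal actions.

Join them by a family of loops in $S$, based at $y(\sigma)$ and constant for $|\sigma|\ge\frac18$. Perturb the loops by $O(\delta)$ to paths $\gamma_\sigma(u)$ from $\phi_h(y(\sigma))$ to $y(\sigma)$. Since $S$ is $\omega_0$-isotropic, the function
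\[
a(\sigma)=\int_0^1\omega_\delta(\partial_u\gamma,\partial_\sigma\gamma)\,du
\]
is $O(\delta)$, and so is its integrand. The equality of actions says that $\int a\,d\sigma=0$.

Append to $\gamma_\sigma$ a small ellipse in a Darboux chart at $y(\sigma)$, whose signed area cancels $\int_{-1}^\sigma a$. Take one semiaxis to be $\sqrt\delta$ for $|\sigma|\le\frac18$, cut off to zero before $|\sigma|=\frac14$. The other is then $O(\sqrt\delta)$ and smooth in $\sigma$. We now have $a\equiv0$ and $\omega_\delta(\partial_u\gamma,\partial_\sigma\gamma)=O(\sqrt\delta)$.

The Conley--Zehnder index classifies symplectic paths with nondegenerate endpoint up to homotopy \cite{SZ}. So the equality of degrees provides a smooth family of symplectic maps
\[
\Psi_{\sigma,u}:T_{\gamma_\sigma(0)}Y\to T_{\gamma_\sigma(u)}Y,
\]
equal to the identity for $u=0$ and for $|\sigma|\ge\frac14$, such that $1$ is never an eigenvalue of $\Psi_{\sigma,1}\circ d\phi_h$.

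Prescribe the $2$-jet of $K_{\sigma,u}$ at $\gamma_\sigma(u)$ so that its value is $0$, the path $\gamma_\sigma$ is a trajectory, and the linearized flow is $\Psi_{\sigma,u}$. Extend these jets and cut off close enough to $\gamma_\sigma(u)$ that $|K|<\rho$. Differentiating $K_{\sigma,u}(\gamma_\sigma(u))=0$ in $\sigma$ gives $\partial_\sigma K=\pm\omega_\delta(\partial_u\gamma,\partial_\sigma\gamma)$ along $\gamma$, which proves (3).
\end{proof}

Let $\beta$ be a compactly supported cutoff in the coordinates of $D$ other than $\sigma$. We take it to be independent of $t$ for $|t|\le4$, and equal to $1$ when in addition the other coordinates lie in $[-\frac34,\frac34]$. Let $\psi$ be the time-one map of the Hamiltonian $\beta(v)K_{\sigma,u}(y)$ on $M$. Let $\phi_\eta$ be the time-one map of $\kappa f_\eta$, and set
\[
\varphi_\eta=\psi\circ\phi_\eta .
\]
We fix $\delta$ small, and then $\rho$ small compared with $\kappa$.

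\subsection{Counting the fixed points}

\begin{lemma}\label{drift}
For $0<\eta\le1$, the fixed points of $\varphi_\eta$ are the critical points of $f$, and they are nondegenerate.
\end{lemma}

\begin{proof}
The functions $f_\eta$ are bounded in $C^2$ uniformly in $\eta$. So for small $\delta$ the fixed points of $\phi_\eta$ are the critical points of $f_\eta$, and they are nondegenerate. They lie outside the tube. It remains to exclude a fixed point $x$ for which $\phi_\eta(x)$ lies in the support of $\beta K$.

For such an $x$, both the trajectory of $\kappa f_\eta$ and the following trajectory of $\beta K$ stay in the tube. There, after choosing the sign of $s$, any Hamiltonian flow has $\dot s$ equal to a fixed positive multiple of the $t$-derivative of its Hamiltonian. The coordinate $t$ changes by $O(\kappa)$ along the first trajectory and by $O(\rho)$ along the second.

If $|t(x)|\le\frac72$, then $s$ strictly increases along the first trajectory by Lemma \ref{flat}, and is constant along the second. If $|t(x)|>\frac72$, then $s$ increases by a fixed multiple of $\kappa$ along the first, and changes by $O(\rho)$ along the second. In both cases $x$ is not fixed.
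\end{proof}

Let $F^\circ$ be the interior in $F$ of $\{|G|<2,\ \chi_0=1\}$. It contains $Z$.

\begin{lemma}\label{clean}
The map $\varphi_0$ fixes $F^\circ$ pointwise, and $\ker(d\varphi_0-\mathrm{id})=TF^\circ$ along $F^\circ$.
\end{lemma}

\begin{proof}
Near $F^\circ\cap F_\pm$ we have $f_0=\mathrm{const}\pm|z|^2$ and $\psi=\mathrm{id}$, and the claim follows because $\kappa$ is small. Near the part of $F^\circ$ in the bridge we have $f_0=h(y)$, so $\phi_0=\phi_h\times\mathrm{id}$. Where $\beta=1$, the only coordinate of $D$ which moves under $\beta K$ is $w$, with velocity proportional to $\partial_\sigma K$. By Lemma \ref{return}(3), the trajectories in question stay in that region. So near the bridge
\[
\varphi_0(y,\sigma,w,s,\dots,t)=\big(\psi_\sigma\phi_h(y),\ \sigma,\ w+e(y,\sigma),\ s,\dots,t\big),
\]
where $e(y(\sigma),\sigma)=0$. Both assertions now follow from Lemma \ref{return}(2).
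\end{proof}

We use a standard fact about such clean fixed manifolds \cite{Weinstein}. Let $\varphi_\eta'$ be a smooth Hamiltonian isotopy with $\varphi_0'=\varphi_0$, and let $W$ be its generating Hamiltonian at $\eta=0$. Suppose that $W|_Z$ is Morse and has no critical points on $\partial Z$. Let $U$ be a sufficiently thin tubular neighborhood of the interior of $Z$, depending only on $\varphi_0$. Then for small $\eta>0$ the fixed points of $\varphi_\eta'$ in $U$ are nondegenerate and correspond bijectively to the critical points of $W|_Z$. Indeed, the image of $d\varphi_0-\mathrm{id}$ is the symplectic orthogonal of $TF^\circ$. After solving that component of the fixed point equation by the implicit function theorem, one is left with the equation $\eta\,d(W|_{F^\circ})+O(\eta^2)=0$ in $T^*F^\circ$.

\begin{proof}[Proof of Theorem \ref{D}]
At $x\in F^\circ$, the generating Hamiltonian of the family $\varphi_\eta$ at $\eta=0$ equals the average of $\kappa\,\partial_\eta f_\eta$ over the trajectory of $\kappa f_0$ from $x$. On that trajectory $\partial_\eta f_\eta=G$ is constant. So this Hamiltonian restricts to $\kappa G$ on $F^\circ$.

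Choose a function $g$ with compact support in $U$ and $g|_Z=\kappa(G_1-G)$. Let $\varphi_\eta'$ be $\varphi_\eta$ followed by the time-$\eta$ flow of $g$. For this family $W|_Z=\kappa G_1$. So for small $\eta>0$ the map $\varphi_\eta'$ has exactly $2r$ fixed points in $U$, all nondegenerate. Outside $U$ its fixed points are those of $\varphi_\eta$. By Lemma \ref{drift}, these are the $\Morse(M)-4r$ unselected critical points of $f$, and they are nondegenerate. Thus $\varphi_\eta'$ is a nondegenerate Hamiltonian diffeomorphism of $(M,\omega_\delta)$ with $\Morse(M)-2r$ fixed points.
\end{proof}

\section{Construction of the projective manifolds}\label{s5}

Fix $b=r+1$, and put
\[
\mathsf G=PU(2)\times PU(3)^b,\qquad \mathcal B=B\mathsf G\times\mathbb{CP}^\infty\times\mathbb{CP}^\infty .
\]
Let $h_1,h_2\in H^2(\mathcal B;\Z)$ be the generators coming from the last two factors.

\subsection{Torsion in the classifying space}

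The prime $3$ dominates the torsion of $\mathcal B$ in the lowest degree, and the prime $2$ dominates in all high degrees.

\begin{lemma}\label{torsion}
\begin{enumerate}
\item $H^*(\mathcal B;\F_2)$ is a polynomial ring, and $H^*(\mathcal B;\Z)$ has no $p$-torsion for $p\ge5$.
\item $H_2(\mathcal B;\Z)\cong\Z^2\oplus(\Z/3)^r\oplus\Z/6$.
\item There is $d_0$ such that $\tau_2(H^d(\mathcal B;\Z))\ge\tau_3(H^d(\mathcal B;\Z))+r$ for all $d\ge d_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $BSU(j)\to BPU(j)$ is an equivalence at primes not dividing $j$, and $PU(2)=SO(3)$. This gives (1), with
\[
H^*(\mathcal B;\F_2)=\F_2[w_2,w_3]\otimes\F_2[c_2,c_3]^{\otimes b}\otimes\F_2[h_1,h_2].
\]
Part (2) follows from $H_2(B\mathsf G;\Z)=\pi_1(\mathsf G)$.

For (3), consider the polynomial subring on $w_2^2$, $w_3$, the Chern classes, $h_1$ and $h_2$. For every $x$ in it we have $Sq^1x=0$, so $Sq^1(w_2x)=w_3x$. The subring has $2b+4$ generators, including ones of degrees $2$ and $3$. The rank of $Sq^1:H^{d-1}\to H^d$ is at most $\tau_2(H^d(\mathcal B;\Z))$. Hence for large $d$ the latter is at least a positive constant times $d^{2b+3}$.

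By Quillen \cite{Quillen}, $H^*(\mathcal B;\F_3)$ is finitely generated, and its Krull dimension is the largest rank of an elementary abelian $3$-subgroup of $\mathsf G\times T^2$. This rank is $1$ for $SO(3)$ and $2$ for $PU(3)$. Indeed, such a subgroup of $PU(3)$ either lies in a torus, or acts irreducibly on $\mathbb C^3$ through a Heisenberg group and has order $9$. So the Krull dimension is $2b+3$, and
\[
\tau_3(H^d(\mathcal B;\Z))\le\dim H^d(\mathcal B;\F_3)=O(d^{2b+2}).\qedhere
\]
\end{proof}

\subsection{Approximation by projective manifolds}

\begin{prop}\label{approx}
For all $n\ge3$ and $N\ge1$ there is a projective manifold $M$ of complex dimension $n$ with an $n$-connected map $M\to\mathcal B$, such that $M$ has ample canonical bundle, no rational curves, minimal Chern number $N$, and $b_2=h^{1,1}=2$.
\end{prop}

\begin{proof}
The group $\mathsf G_{\mathbb C}=PGL_2\times PGL_3^b$ acts by conjugation on the space $V_0$ of pairs of elements of $\mathrm{Mat}_2\oplus\mathrm{Mat}_3^{\oplus b}$. Call a pair \emph{good} if it generates each matrix factor and its first member has nonzero trace. Good pairs form a dense Zariski open set. Let $V=V_0^{\oplus R}$, where $R>n+\dim\mathsf G$ is a multiple of $N$.

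Suppose that $v\in V$ has a good component. Then no nontrivial one-parameter subgroup has a limit on $v$, since that would give an invariant subspace in some matrix factor. So $[v]\in\mathbb P(V)$ is stable by the Hilbert--Mumford criterion \cite{GIT}. An element fixing $[v]$ fixes $v$ because of the trace, and is therefore trivial. Hence the open set $O\subset\mathbb P(V)$ of stable points with trivial stabilizer has complement of codimension at least $R$.

Let $Q=\mathbb P(V)/\!/\mathsf G_{\mathbb C}$, and let $Q^\circ=O/\mathsf G_{\mathbb C}$, a smooth open subset. Its complement in $Q$ has codimension at least $R-\dim\mathsf G>n$. The cone over $O$ is $(2R-2)$-connected, and is a principal $\mathsf G_{\mathbb C}\times\mathbb C^*$-bundle over $Q^\circ$. So the classifying map $Q^\circ\times\mathbb{CP}^R\to\mathcal B$ is $n$-connected. The class $h_1$ comes from $\mathcal O(1)$ on $\mathbb P(V)$, and the canonical class of $Q^\circ$ is $-(\dim V)h_1$. Choose a multiple $e$ of $N$ such that $\mathcal O(e)$ descends to a very ample bundle on $Q$, and embed $Q$ in a projective space by it.

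A very general hypersurface of sufficiently high degree in a projective space contains no rational curves \cite{Clemens,Voisin}. Let $X_1$ be the intersection of $Q$ with such a hypersurface, of degree $d_1$. Let $X_2\subset\mathbb{CP}^R$ be another one, of degree $d_2$. Let $M$ be the intersection of $X_1\times X_2$ with $\nu=\dim Q+R-2-n$ general hyperplanes in the Segre embedding.

Then $M$ has dimension $n$ and contains no rational curves. By the codimension estimate it lies in $Q^\circ\times\mathbb{CP}^R$, and it is smooth by Bertini's theorem. By the Lefschetz theorem of Goresky--MacPherson \cite[Part II, Section 1.2]{GM}, the inclusion of a general hyperplane section in a smooth quasi-projective variety of dimension $m$ is $(m-1)$-connected. So $M\to\mathcal B$ is $n$-connected. In particular $M$ is simply connected, and $H^2(M;\Z)$ has the algebraic classes $h_1,h_2$ as a basis. By adjunction,
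\[
K_M=k_1h_1+k_2h_2,\qquad k_1=e(d_1+\nu)-\dim V,\quad k_2=d_2+\nu-R-1 .
\]
For large $d_1$, the number $k_1$ is a positive multiple of $N$. Choose $d_2$ so that $k_2/N$ is a large prime not dividing $k_1$. Then $K_M$ is ample and the minimal Chern number is $\gcd(k_1,k_2)=N$.
\end{proof}

\subsection{Proof of Theorem \ref{E}}

Choose $c\ge3$ with $2c-2\ge d_0$, and put
\[
E_0=2\sum_{i=0}^{2c}\tau(H^i(\mathcal B;\Z)),\qquad k=\max(d_0,\ 2c+2+2E_0).
\]
Let $n\ge2k+3$ and $N=n-c$, and take $M$ from Proposition \ref{approx}. In degrees below $n$, its cohomology ring with any coefficients is that of $\mathcal B$. So (C1) and (C2) follow from Lemma \ref{torsion}, and (D1) is clear.

We have $\tau(\Gamma\oplus\Gamma')\ge\tau(\Gamma')$ for all $\Gamma$ and $\Gamma'$. Comparing \eqref{eq:smale} with the definition of $\Fl$ therefore gives $\Morse(M)-\Fl(M,\omega)\le E_0$. Let $a\in H^i(M;\F_p)$ be nonzero, with $i\le2c+1$. There is $j\ge E_0$ with $i+2j\in\{k,k+1\}$. The $j+1$ classes $a\,h_1^{l}h_2^{j-l}$ are linearly independent, because $H^*(\mathcal B;\F_p)$ is a free $\F_p[h_1,h_2]$-module. This proves (C3).

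Finally, $H_2(M;\Z)$ has $r$ invariant factors equal to $3$. By Poincar\'e duality,
\[
H_{2N+2}(M;\Z)\cong H^{2c-2}(\mathcal B;\Z).
\]
By Lemma \ref{torsion}(3), at least $r$ invariant factors of this group are prime to $3$. This proves (D2). \qed

\end{document}
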